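\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title[Geodesics and Hecke algebras]{Geodesics and the algebraic PBW theorem for Hecke algebras of complex orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a connected complex manifold and $G$ a finite group of automorphisms of $X$. Etingof \cite{Et} defined the Hecke algebra of this pair by imposing polynomial relations on the loops around reflection hypersurfaces in the braid group of $X/G$. Finite, affine and double affine Hecke algebras are special cases. His flatness theorem states that if $\pi_2(X)\otimes\QQ=0$, then for \emph{formal} parameters this algebra is a flat deformation of the group algebra of the orbifold fundamental group $\Gamma$.

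In \cite{Et}, Subsection 4.6, he asks whether the same hypothesis gives the \emph{algebraic PBW theorem}: the Hecke algebra is a free module over the ring of Laurent polynomials in the parameters. Such a statement controls every numerical value of the parameters. It has been known for the algebras attached to Weyl groups, for Riemann surfaces of positive genus, and for finite complex reflection groups. In the last case it is the freeness conjecture of Brou\'e, Malle and Rouquier \cite{BMR}, which was settled with the help of the Shephard--Todd classification and of computers.

Here we prove the algebraic PBW theorem for all nonpositively curved orbifolds, and show that the answer to the question as posed is negative.

In more detail, suppose that $X$ has a complete $G$-invariant Riemannian metric without conjugate points. We prove that the Hecke algebra is free, already over the integral parameter ring, and that a basis is given by the geodesics joining two generic points of $X/G$ (Theorem \ref{pbw}). This applies to every manifold for which flatness is deduced in the examples of \cite{Et}, Subsection 3.7. In particular, it covers all complex crystallographic groups and all discrete groups of automorphisms of bounded symmetric domains. For a vector space $X$ it gives a proof of the Brou\'e--Malle--Rouquier conjecture that uses no classification. We also show that the Hecke algebra is a free module over the Hecke algebra of the stabilizer of any point (Theorem \ref{par}). The linear case of this is the parabolic freeness conjecture of Malle and Rouquier \cite{MR}, which was open.

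The geometric hypothesis cannot be replaced by any condition on the homotopy type of $X$. We give a smooth contractible affine threefold with an involution whose Hecke algebra has torsion (Theorem \ref{counter}).

Section 2 contains the main step, which needs no assumption on curvature or on $\pi_2$: for any complete invariant metric, the Hecke algebra is spanned by locally minimal geodesics. In Section 3 we deduce the freeness theorems and construct the counterexample. Section 4 compares the results and methods with earlier work.

\section{Geodesics in the Hecke algebra}

\subsection{The Hecke algebra}\label{defs}

We allow $G$ to be infinite. Thus $G$ is a group of holomorphic automorphisms of a connected complex manifold $X$, acting properly discontinuously. Let $Z$ be the set of points with nontrivial stabilizer. It is a locally finite union of closed complex submanifolds of positive codimension. For $U\subset X$ we put $U'=U\setminus Z$. The \emph{braid group} is $B=\pi_1(X'/G)$.

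A \emph{reflection hypersurface} is a component $Y$ of codimension $1$ of the fixed set of some $g\ne1$. Its pointwise stabilizer is cyclic, of order $n_Y$. A small counterclockwise loop around the image of $Y$ in $X/G$ is called a \emph{meridian} of $Y$. The meridians of $Y$ form a conjugacy class $C_Y\subset B$.

Let $R$ be a commutative ring. For each $Y$ choose a polynomial
$$
P_Y(T)=T^{n_Y}-\sum_{j=0}^{n_Y-1}a_{jY}T^j,\qquad a_{jY}\in R,\quad a_{0Y}\in R^\times,
$$
depending only on the $G$-orbit of $Y$.

\begin{definition}
The Hecke algebra $\HH=\HH(X,G)$ is the quotient of $R[B]$ by the relations $P_Y(T)=0$, $T\in C_Y$.
\end{definition}

Every such algebra is obtained by base change from the one over $R_{\rm univ}=\ZZ[a_{jY},a_{0Y}^{-1}]$, where the $a_{jY}$ are indeterminates. The algebra in Etingof's question corresponds to
\begin{equation}\label{qpar}
R=\CC[q_{jY}^{\pm1}],\qquad P_Y(T)=\prod_{j=1}^{n_Y}(T-e^{2\pi ij/n_Y}q_{jY}).
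\end{equation}
The algebra in his flatness theorem is its completion at $q_{jY}=1$.

Let $\widetilde X$ be the universal cover of $X$, and $\Gamma$ the group of all lifts of elements of $G$ to $\widetilde X$. Then $\Gamma$ is the orbifold fundamental group of $X/G$. By van Kampen's theorem it is the quotient of $B$ by the relations $T^{n_Y}=1$, $T\in C_Y$. The pairs $(X,G)$ and $(\widetilde X,\Gamma)$ have the same quotient orbifold, and hence the same Hecke algebra.

\subsection{Paths}

Fix a complete $G$-invariant Riemannian metric on $X$, with distance function $d$. It need not be Hermitian. All paths are assumed rectifiable.

For $x,y\in X'$, paths in $X'$ from $x$ to a point of $Gy$ are the same as paths in $X'/G$ between the images of $x$ and $y$. Let $\HH(x,y)$ be the free $R$-module on the homotopy classes of such paths, modulo the relations obtained by inserting $P_Y(T)$, $T\in C_Y$, into a path. We write $[\gamma]$ for the class of $\gamma$.

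Concatenation makes these modules into an $R$-linear category with $\HH(x,x)=\HH$; the product $[\beta][\gamma]$ means $\gamma$ followed by $\beta$. Classes of paths are invertible, so any path from $x$ to $y$ identifies $\HH(x,y)$ with $\HH$. We denote by $F_\ell\HH(x,y)$ the span of the paths of length at most $\ell$.

\subsection{Riemannian preliminaries}\label{prelim}

Call a pair $(x,y)\in X'\times X'$ \emph{generic} if every geodesic from $x$ to a point of $Gy$ lies in $X'$.

\begin{lemma}\label{generic}
(i) Almost all pairs are generic.

(ii) Let $p\in X$ be a point for which $\exp_p$ is a diffeomorphism. Then for almost all $y$, the geodesics from $p$ to the points of $Gy$ meet $Z$ at most at $p$. In particular, if $p\in X'$, then $(p,y)$ is generic for almost all $y$.
\end{lemma}

\begin{proof}
The group $G$ is countable, and $Z$ is a countable union of submanifolds of real codimension at least $2$. So the set swept out by $TX|_Z$ under the geodesic flow has measure zero in $TX$. The map $TX\to X\times X$, $(x,v)\mapsto(x,\exp_xv)$, is a smooth map between manifolds of equal dimension, so it takes this set to a null set. This gives (i). For (ii), note that the cone over $\exp_p^{-1}(Z)$ has measure zero in $T_pX$.
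\end{proof}

Let $p\in X$. The stabilizer $W=G_p$ acts faithfully and $\CC$-linearly on $V=T_pX$. Let $B_r\subset V$ be the open ball of radius $r$. We call $U=\exp_p(B_r)$ a \emph{normal ball} if $r$ is less than the injectivity radius at $p$ and $gU\cap U=\emptyset$ for $g\notin W$.

In this case $\exp_p$ identifies $B_r'/W$ with an open subset of $X'/G$. It matches the reflection hyperplanes of $W$ with the reflection hypersurfaces through $p$. It preserves their coorientations, since its derivative at $0$ is the identity, and so it takes meridians to meridians. We give $(V,W)$ the polynomials of these hypersurfaces. Since $B_r'/W\subset V'/W$ is a homotopy equivalence, we obtain the following principle.
\begin{itemize}
\item[(L)] A linear relation between paths in $B_r'$ which holds for $(V,W)$ also holds for their images in $(X,G)$.
\end{itemize}

\begin{lemma}\label{radial}
Let $U$ be a normal ball centered at $p$, and $\varepsilon>0$. Any path in $U'$ from $u$ to $v$ is homotopic in $U'$ to a path of length less than $d(u,p)+d(p,v)+\varepsilon$.
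\end{lemma}

\begin{proof}
In normal coordinates, $U'$ is stable under multiplication by any $\rho\in(0,1]$. Given the path $\beta$, go radially from $u$ to $\rho u$, follow $\rho\beta$, and go radially from $\rho v$ to $v$. The length of $\rho\beta$ tends to $0$ with $\rho$.
\end{proof}

\subsection{The spanning theorem}

A geodesic is \emph{locally minimal} if no path with the same endpoints which is sufficiently close to it in the uniform topology is shorter.

\begin{theorem}\label{span}
For every generic pair $(x,y)$ and every $\ell\ge0$, the $R$-module $F_\ell\HH(x,y)$ is spanned by the locally minimal geodesics from $x$ to $Gy$ of length at most $\ell$.
\end{theorem}

The proof has two parts. We first reduce the theorem to the linear actions of the stabilizers. We then use this reduction itself to treat linear actions, by induction on the order of the group.

\subsection{A lemma on shortening}

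Let $W\subset GL(V)$ be a finite group, with given polynomials $P_Y$. We say that $(V,W)$ has \emph{property} (S) if the following holds: whenever all the straight segments from $a$ to the points of $Wb$ lie in $V'$, they span $\HH(a,b)$. The condition on $(a,b)$ is just genericity for an invariant Euclidean metric.

\begin{lemma}\label{short}
Let $(x,y)$ be generic and $\ell\ge0$. Assume that $(T_pX,G_p)$ has property {\rm(S)} for every point $p$ lying on a path in $X$ of length at most $\ell$ from $x$ to $Gy$. Then the conclusion of Theorem \ref{span} holds for $x,y,\ell$.
\end{lemma}

\begin{proof}
Let $M\subset\HH(x,y)$ be the span of the locally minimal geodesics of length at most $\ell$. Call a path in $X'$ from $x$ to $Gy$ \emph{bad} if its class is not in $M$. Suppose that there is a bad path of length at most $\ell$, and let $\lambda\le\ell$ be the infimum of the lengths of all bad paths.

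Choose bad paths $\gamma_i:[0,1]\to X'$ of constant speed $\lambda_i\to\lambda$. By completeness and the Arzel\`a--Ascoli theorem, we may assume that they converge uniformly to a $\lambda$-Lipschitz path $\gamma:[0,1]\to X$. Since $Gy$ is closed and discrete, we may also assume that $\gamma_i(1)=\gamma(1)$. The path $\gamma$ may meet $Z$, but property (S) holds at all its points. We will use the following observation.
\begin{itemize}
\item[$(*)$] Let $0\le s<t\le1$ and $c<\lambda(t-s)$. Then for large $i$, the class of $\gamma_i|_{[s,t]}$ does not lie in $F_c\HH(\gamma_i(s),\gamma_i(t))$.
\end{itemize}
Indeed, otherwise $[\gamma_i]$ is a linear combination of paths of length at most $\lambda_i(1-(t-s))+c$. For large $i$ this number is less than $\lambda$, so none of these paths is bad, and $[\gamma_i]\in M$.

\emph{Step 1: $\gamma$ is a broken geodesic of speed $\lambda$.}
Fix $t$, put $p=\gamma(t)$, and take a normal ball $U$ of radius $r$ around $p$. Let $s\ne t$ satisfy $\lambda|s-t|<r$. For large $i$, the part of $\gamma_i$ between $s$ and $t$ lies in $U'$. By Lemma \ref{radial}, it is homotopic to a path of length at most $d(\gamma(s),p)+o(1)$. So $(*)$ gives
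$$
d(\gamma(s),\gamma(t))\ge\lambda|s-t|.
$$
As $\gamma$ is $\lambda$-Lipschitz, it is a minimizing geodesic of speed $\lambda$ between $s$ and $t$. Thus $\gamma$ is a geodesic on each side of every $t$, and by compactness it has finitely many corners.

\emph{Step 2: each corner can be straightened by an element of its stabilizer.}
Let $0<t<1$, $p=\gamma(t)$ and $W=G_p$. For small $s>0$ we have
$$
\gamma(t-s)=\exp_p(su),\qquad\gamma(t+s)=\exp_p(sv),\qquad|u|=|v|=\lambda .
$$
We claim that $wv=-u$ for some $w\in W$. If not, then $\lambda>0$ and there is $\kappa<1$ with $|u-wv|\le2\kappa\lambda$ for all $w\in W$.

Choose $\varepsilon>0$ with $(1+\varepsilon)\kappa<1$. Choose a normal ball $\exp_p(B_r)$ such that $\exp_p$ is $(1+\varepsilon)$-Lipschitz on $B_r$, and fix a small $s$ with $\lambda s<r$. For large $i$ we can write $\gamma_i|_{[t-s,t+s]}=\exp_p\circ\,\beta_i$. Here $\beta_i$ is a path in $B_r'$ from $a_i$ to $b_i$, with $a_i\to su$ and $b_i\to sv$.

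By Lemma \ref{generic}(ii), applied to $T_pX$, there are points $b_i^*$ such that $(a_i,b_i^*)$ is generic, the segment from $b_i^*$ to $b_i$ lies in $B_r'$, and $|b_i^*-b_i|\to0$. By property (S), $[\beta_i]$ is a linear combination of the polygonal paths
$$
a_i\to wb_i^*\to wb_i,\qquad w\in W.
$$
These lie in $B_r'$, and their lengths tend to $s|u-wv|\le2\kappa\lambda s$. By (L), the class of $\gamma_i|_{[t-s,t+s]}$ is a linear combination of paths of length at most $2(1+\varepsilon)\kappa\lambda s+o(1)$. This contradicts $(*)$, and the claim follows.

\emph{Step 3: conclusion.}
At the first corner $t$ of $\gamma$, replace $\gamma|_{[t,1]}$ by $w\gamma|_{[t,1]}$, with $w$ as in Step 2. This removes that corner, and the later corners still satisfy the conclusion of Step 2. Repeating, we obtain a geodesic from $x$ to $Gy$ with the same image in $X/G$ as $\gamma$. It lies in $X'$, because $(x,y)$ is generic. Hence $\gamma$ lies in $X'$ too. The stabilizers along $\gamma$ are therefore trivial, and by Step 2 the path $\gamma$ is itself a geodesic.

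All paths with the same endpoints which are uniformly close to $\gamma$ are homotopic to it in $X'$. They include $\gamma_i$ for large $i$. So all of them are bad, and have length at least $\lambda$. Thus $\gamma$ is a bad, locally minimal geodesic of length $\lambda\le\ell$. This contradicts the definition of $M$.
\end{proof}

\subsection{The linear case}

\begin{proposition}\label{linear}
Every finite group $W\subset GL(V)$ has property {\rm(S)}, for any ring $R$ and any polynomials $P_Y$.
\end{proposition}

\begin{proof}
We use induction on $|W|$, the case $W=1$ being trivial. Fix an invariant Hermitian metric and write $V=V^W\oplus V_1$. Then $V'=V^W\times V_1'$. The projection to $V_1$ identifies the modules $\HH(a,b)$ for $V$ and $V_1$, and takes segments to segments. So we may assume that $V^W=0$.

Suppose first that $\dim V=1$, and let $n=|W|$. A path from $a$ to $Wb$ is determined up to homotopy by its total change of argument $\theta$, which runs through a coset of $\frac{2\pi}{n}\ZZ$. Multiplication by the meridian $T$ adds $2\pi/n$ to $\theta$. Thus $\HH(a,b)\cong R[T^{\pm1}]/(P(T))$. Since $P$ is monic of degree $n$ with invertible constant term, any $n$ consecutive powers of $T$ span this module. For a generic pair, the segments are the $n$ consecutive classes with $|\theta|<\pi$.

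Now let $\dim V\ge2$, and fix $a\in V'$. For $b\in V'$, let $E(b)\subset\HH(a,b)$ be the span of the paths of length \emph{strictly} less than $|a|+|b|$. A path in $V$ from $a$ to $Wb$ of such length does not pass through $0$. The stabilizers of its points are therefore proper subgroups of $W$, and have property (S) by induction. So Lemma \ref{short} applies. On the other hand, a segment from $a$ to $Wb$ which misses $0$ has length less than $|a|+|b|$. We conclude that
\begin{equation}\label{Eb}
\text{for generic $(a,b)$, the module $E(b)$ is the span of the segments.}
\end{equation}
It remains to prove that $E(b)=\HH(a,b)$ for generic $(a,b)$.

Consider the continuous function
$$
\delta(b)=|a|+|b|-\max_{w\in W}|a-wb| .
$$
It is positive outside the set $N=\bigcup_{w\in W}\mathbb R_{\le0}\,wa$. Let $(a,b)$ be generic, and let $\beta$ be a path in $V'$ from $b$ to $b_1$ of length $\mu<\delta(b)/2$. A segment from $a$ to $Wb$, followed by the appropriate translate of $\beta$, has length at most
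$$
|a|+|b|-\delta(b)+\mu<|a|+|b|-\mu\le|a|+|b_1| .
$$
By \eqref{Eb}, this means that
\begin{equation}\label{move}
[\beta]\,E(b)\subset E(b_1).
\end{equation}

Now take any element of $\pi_1(V'/W,b)$, and represent it by a polygonal path $\beta$ in $V'$ from $b$ to $Wb$. Its endpoints are not in $N$, by genericity. The set $N$ is a finite union of rays in a real vector space of dimension at least $4$, so after a small perturbation $\beta$ misses $N$. Then $\delta\ge\delta_0>0$ along $\beta$.

Subdivide $\beta$ into segments of length less than $\delta_0/4$. By Lemma \ref{generic}(ii), we can move the interior vertices slightly so that each forms a generic pair with $a$. Then \eqref{move} applies to each segment in turn, and gives $[\beta]E(b)\subset E(b)$.

Thus $E(b)$ is stable under $\pi_1(V'/W,b)$. This group acts transitively on the homotopy classes of paths from $a$ to $Wb$, and $E(b)$ contains one such class. Hence $E(b)=\HH(a,b)$.
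\end{proof}

\subsection{Proof of Theorem \ref{span}}

By Proposition \ref{linear}, the hypothesis of Lemma \ref{short} is always satisfied. \qed

\medskip
Here is a first application, to manifolds whose second homotopy group may be infinite.

\begin{corollary}
If $X$ has a complete invariant metric whose Ricci curvature is bounded below by a positive constant, then $\HH(X,G)$ is a finitely generated $R$-module. This holds for every finite group acting on a Fano manifold.
\end{corollary}

\begin{proof}
By the second variation argument of Bonnet and Myers, locally minimal geodesics have length at most some $\ell$. For generic $(x,y)$, the geodesics from $x$ to $Gy$ of length at most $\ell$ form a compact set, on which the homotopy class in $X'$ is locally constant. So they represent finitely many classes, and Theorem \ref{span} applies.

On a Fano manifold, Yau's theorem \cite{Y} says that a positive form representing $2\pi c_1$ is the Ricci form of a unique K\"ahler metric in that class. If the form is $G$-invariant, then so is the metric.
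\end{proof}

\section{Freeness of Hecke algebras}

\subsection{The algebraic PBW theorem}

Suppose that the metric on $X$ has no conjugate points; for example, its sectional curvature may be nonpositive. By the Cartan--Hadamard theorem, all exponential maps of $\widetilde X$ are then diffeomorphisms. Choose a generic pair $(x,y)$ for $(\widetilde X,\Gamma)$. For $g\in\Gamma$, let $T_g\in\HH(x,y)$ be the class of the unique geodesic from $x$ to $gy$.

\begin{theorem}\label{pbw}
Let $X$ have a complete $G$-invariant Riemannian metric without conjugate points. Then for any $R$ and any polynomials $P_Y$, the algebra $\HH(X,G)$ is a free $R$-module, with basis $T_1^{-1}T_g$, $g\in\Gamma$. Moreover, the elements $T_g$ with $d(x,gy)\le\ell$ form a basis of $F_\ell\HH(x,y)$.
\end{theorem}

\subsection{Linear independence}

For finite $G$, the next lemma follows from the flatness theorem of \cite{Et}, and the extension to infinite $G$ is indicated there in a remark. We include a topological proof, so that our results do not depend on Cherednik algebras.

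\begin{lemma}\label{indep}
Let $\pi_2(X)\otimes\QQ=0$ and $R=R_{\rm univ}$. Then elements of $B$ with distinct images in $\Gamma$ are $R$-linearly independent in $\HH$.
\end{lemma}

\begin{proof}
Passing to $\widetilde X$, we may assume that $X$ is simply connected and $G=\Gamma$. Then $H_2(X,\QQ)=0$ by the Hurewicz theorem. Remove from $X$ the components of fixed sets of complex codimension at least $2$, and the intersections of distinct reflection hypersurfaces. This changes neither $X'$ nor $H_2(X)$. So we may assume that $Z$ is a disjoint union of reflection hypersurfaces.

The coefficients of a given linear relation involve the parameters of finitely many orbits of hypersurfaces. Let $A=\CC[[\tau_{jY}]]$, with $Y$ running over these orbits, and let $\mathfrak m$ be its maximal ideal. Define $R\to A$ by the formula for $P_Y$ in \eqref{qpar}, with $q_{jY}=e^{\tau_{jY}}$ for these orbits and $q_{jY}=1$ for the others. This map is injective on the subring generated by the parameters of the chosen orbits.

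Let $F=\CC[\Gamma]$. It suffices to deform the regular representation $F$ to a representation of $B$ on $F[[\tau]]$ satisfying the Hecke relations. Indeed, apply the given relation to the vector $1$. The terms of lowest degree in $\tau$ give a linear relation between distinct elements of $\Gamma$, so all the coefficients must vanish.

Let $\pi:X\to X/\Gamma$ be the projection, $j:X'/\Gamma\to X/\Gamma$ the inclusion, and $\mathcal L_1$ the local system on $X'/\Gamma$ defined by $F$. We first show that
$$
H^2(X/\Gamma,\mathcal E)=0,\qquad\text{where }\mathcal E=j_*\mathcal{E}nd(\mathcal L_1).
$$
A section of $\mathcal E$ over $U$ is a locally constant map $f:\pi^{-1}(U)'\to{\rm End}\,F$ with $f(gx)=gf(x)g^{-1}$. It extends uniquely to $\pi^{-1}(U)$. It is determined by the map $h(x)=f(x)1$, through the formula $f(x)g=g\,h(g^{-1}x)$, and $h$ may be any locally constant map to $F$. Hence $\mathcal E=\pi_*\underline F$, where $\underline F$ is the constant sheaf. The higher direct images of $\underline F$ vanish, because the preimage of a small ball in $X/\Gamma$ is a disjoint union of balls. So
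$$
H^2(X/\Gamma,\mathcal E)=H^2(X,F)={\rm Hom}(H_2(X,\ZZ),F)=0.
$$

Suppose that $\mathcal L_1$ has been lifted to a local system $\mathcal L_k$ of free $A/\mathfrak m^k$-modules satisfying the Hecke relations. For open $U\subset X/\Gamma$, consider the liftings of $\mathcal L_k|_{j^{-1}(U)}$ to local systems of free $A/\mathfrak m^{k+1}$-modules which satisfy the Hecke relations along the hypersurfaces meeting $U$. These form a stack on $X/\Gamma$. The automorphism sheaf of any object is $\mathcal E\otimes\mathfrak m^k/\mathfrak m^{k+1}$.

Locally, liftings exist and are unique up to isomorphism. This is clear away from $\pi(Z)$. Near $\pi(Y)$, a local system of the required kind is a free module with an operator killed by $P_Y$. The differences of the roots of $P_Y$ are units. So the module is a direct sum of eigenmodules, which are projective and therefore free, and one just lifts their bases.

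The stack of liftings is thus a gerbe banded by a finite direct sum of copies of $\mathcal E$. A gerbe banded by an abelian sheaf has a global object if its class in the second cohomology of that sheaf vanishes (\cite{Gi}, Chapter IV). So $\mathcal L_{k+1}$ exists. The inverse limit of the fibers of the $\mathcal L_k$ is the required representation.
\end{proof}

\subsection{Proof of Theorem \ref{pbw}}

It is enough to treat $R=R_{\rm univ}$, since both assertions survive base change. Theorem \ref{span}, applied to $(\widetilde X,\Gamma)$, shows that the $T_g$ with $d(x,gy)\le\ell$ span $F_\ell\HH(x,y)$. Hence all the $T_g$ together span $\HH(x,y)$. The braids $T_1^{-1}T_g$ have distinct images in $\Gamma$, and $\pi_2(X)=0$ because $\widetilde X$ is contractible. So they are linearly independent by Lemma \ref{indep}. \qed

\begin{remark}
The argument applies whenever $\pi_2(X)\otimes\QQ=0$ and, for some generic pair in $\widetilde X$, there is only one locally minimal geodesic from $x$ to each $gy$. An example with conjugate points is $\widetilde X=\CC^n\setminus\{0\}$, $n\ge2$, with the product metric of $S^{2n-1}\times\mathbb R$.
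\end{remark}

\subsection{Parabolic subalgebras}

Let $p\in\widetilde X$ and $W=\Gamma_p$. Let $\HH_p=\HH(T_p\widetilde X,W)$, with the polynomials specified in Subsection \ref{prelim}. Placing the base point $y_0$ in a normal ball $U$ around $p$, we get a homomorphism $\HH_p\to\HH$.

\begin{theorem}\label{par}
Under the hypothesis of Theorem \ref{pbw}, the map $\HH_p\to\HH$ is injective. The algebra $\HH$ is free as a left and as a right $\HH_p$-module, with bases consisting of braids and indexed by the cosets of $W$ in $\Gamma$.
\end{theorem}

\begin{proof}
We may assume that $X=\widetilde X$ and $R=R_{\rm univ}$. Reversal of paths exchanges left and right, and replaces each $P_Y$ by its monic reciprocal polynomial. So it suffices to treat the left module.

By Lemma \ref{generic}(ii), we can choose $x\in X'$ so that for every $g\in\Gamma$ the geodesic $\sigma_g$ from $gx$ to $p$ meets $Z$ at most at $p$. Let $\theta_g\in\HH(x,y_0)$ be the class of a path which follows $\sigma_g$ to a point of $U'$ and then goes to $y_0$ inside $U'$. The submodule $\HH_p\theta_g$ depends only on the coset $Wg$. We claim that these submodules span $\HH(x,y_0)$.

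Let $\gamma$ be a path in $X'$ from $x$ to $\Gamma y_0$. By Lemma \ref{radial}, every $y\in U'$ can be reached from $y_0$ by a path $\beta_y$ in $U'$ whose length is bounded independently of $y$. If $(x,y)$ is generic, Theorem \ref{span} expresses $[\beta_y][\gamma]$ through the geodesics from $gx$ to $y$, with $g$ in a finite set independent of $y$.

As $y\to p$, the geodesic from $gx$ to $y$ converges uniformly to $\sigma_g$. Choose $y$ close enough to $p$ with $(x,y)$ generic, which Lemma \ref{generic}(ii) allows. Then each of these finitely many geodesics is homotopic in $X'$ to an initial part of $\sigma_g$ followed by a path in $U'$. Multiplying by $[\beta_y]^{-1}$, we find that $[\gamma]\in\sum_g\HH_p\theta_g$, as claimed.

By Theorem \ref{pbw} for $T_pX$, the algebra $\HH_p$ has a basis of braids $b_w$ lifting the elements $w\in W$. Let $g$ run over representatives of $W\backslash\Gamma$. Then the paths $b_w\theta_g$ span $\HH(x,y_0)$. Their lifts starting at $x$ have distinct endpoints, so they are linearly independent by Lemma \ref{indep}. Thus the $\theta_g$ form a basis over $\HH_p$, and in particular $\HH_p\to\HH$ is injective.
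\end{proof}

\subsection{Examples}

\begin{example}
Let $W\subset GL(V)$ be a finite complex reflection group. By Steinberg's theorem, $V'$ is the complement of the reflection hyperplanes, so $\HH(V,W)$ is the algebra of \cite{BMR}. Theorem \ref{pbw} says that it is free of rank $|W|$ over $R_{\rm univ}$. For any generic pair $(a,b)$, the straight segments from $a$ to $Wb$ give a basis.

The parabolic subgroups of $W$ are the stabilizers of points of $V$. So Theorem \ref{par} shows that $\HH(V,W)$ is a free left and right module of rank $|W|/|W_p|$ over each parabolic Hecke subalgebra. This is Conjecture 2.1 of \cite{MR}.
\end{example}

\begin{example}
Let $\Gamma$ be a discrete group of affine unitary transformations of $\CC^n$. Theorems \ref{pbw} and \ref{par} apply to the flat metric. This covers every finite group acting on a compact complex torus, and in particular the algebras attached in \cite{Et} to finite subgroups of $Sp(2n,\ZZ)$. For Weyl groups we recover the freeness of affine and double affine Hecke algebras.
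\end{example}

\begin{example}
Let $\Gamma_1$ be a discrete group of orientation preserving isometries of the Euclidean or the hyperbolic plane $H$. The product metric on $H^n$ has nonpositive curvature. Hence $\HH(H^n,S_n\ltimes\Gamma_1^n)$ is free for every $n$. These are the higher rank algebras studied in \cite{EGO}.
\end{example}

\begin{example}
The Bergman metric of a bounded symmetric domain is complete, nonpositively curved, and invariant under all automorphisms. So the Hecke algebra of any discrete group of automorphisms of such a domain is free. This includes Kazhdan's example in \cite{Et}, that is, discrete subgroups of $PU(n,1)$ such as Mostow's reflection groups.
\end{example}

\subsection{A counterexample}

We now show that the hypothesis of the formal flatness theorem does not imply the algebraic PBW theorem.

\begin{theorem}\label{counter}
Let $X\subset\CC^4$ be the hypersurface
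$$
2u-3v+w^2t^3(u^2-3v^2)-w^4t^6v^3=1,
$$
and let $G=\ZZ/2$ act by $w\mapsto-w$. Then $X$ is smooth and contractible, and $X^G\cong\CC^2$. If the Hecke relation is $T^2=aT+b$, then as an $R$-module
$$
\HH(X,G)\cong R^2\oplus\bigl(R/(a^2+b)\bigr)^4 .
$$
In particular, $\HH(X,G)$ is not flat over $\CC[q_1^{\pm1},q_2^{\pm1}]$.
\end{theorem}

\begin{proof}
Let $S\subset\CC^3$ be the surface
$$
\frac{(uz+1)^2-(vz+1)^3}{z}=2u-3v+z(u^2-3v^2)-z^2v^3=1 .
$$
Its curve $D=\{z=0\}$ is an affine line, and $(v,z)$ are local coordinates on $S$ along $D$. The functions $\xi=uz+1$ and $\eta=vz+1$ identify $S\setminus D$ with the complement of the cuspidal curve $\xi^2=\eta^3$ in $\CC^2$. Under this identification $z=\xi^2-\eta^3$. Thus $S$ is smooth and $z:S\to\CC$ is a submersion.

The space $S\setminus D$ is homotopy equivalent to the complement of the trefoil knot. So $z:S\setminus D\to\CC^*$ is an isomorphism on homology, and $\pi_1(S\setminus D)$ is the three-strand braid group ${\rm Br}_3$, with generators $\sigma_1,\sigma_2$. A small loop around $D$ becomes a small loop around the cuspidal curve near its smooth point $(1,1)$, and so represents $\sigma_1$.

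The variety $X$ is the subset of $S\times\CC^2$ given by $z=w^2t^3$. Hence it is smooth, and $\phi=(w,t):X\to\CC^2$ is a submersion. The fixed set of $G$ is $Y=D\times\CC_t\cong\CC^2$.

\emph{Homology.} The functions $w^2t^3$ and $wt$ are coordinates on the torus $(\CC^*)^2$. In these coordinates, the restriction of $\phi$ over the torus is
$$
z\times{\rm id}:(S\setminus D)\times\CC^*\to\CC^*\times\CC^*,
$$
which is an isomorphism on homology. Over the coordinate axes, $\phi$ is a trivial fibration with contractible fiber $D$. Add to the torus first the punctured axes and then the origin. At each step we add a closed submanifold to which $\phi$ is transversal. The Thom isomorphism and the five lemma then show that $\phi$ remains an isomorphism on homology. So $X$ is acyclic.

\emph{The braid group.} With $r=w^2$ we have $X'/G=\{z=rt^3,\ r\ne0\}\subset S\times\CC^2$. Its open subset $t\ne0$ is $(S\setminus D)\times\CC^*_t$. This has fundamental group ${\rm Br}_3\times\langle\zeta\rangle$, where $\zeta$ is the loop in $t$. The complement of this subset is the smooth connected divisor $D\times\CC_r^*$.

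Along a small loop around this divisor with $r$ fixed, $t$ winds once and $z$ winds three times. So the loop represents $\sigma_1^3\zeta$. Killing this element gives
$$
B=\langle\sigma_1,\sigma_2\mid\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\ \ \sigma_1^3\sigma_2=\sigma_2\sigma_1^3\rangle .
$$
The meridian of $Y$ is $\sigma_1$. Adding the relation $\sigma_1^2=1$ gives $\Gamma=\ZZ/2=G$. Thus $X$ is simply connected. Being acyclic, it is contractible.

\emph{The Hecke algebra.} Let $H$ be the Iwahori--Hecke algebra of $S_3$, with generators $T_1,T_2$ satisfying $T_i^2=aT_i+b$. Let $J$ be the ideal generated by $T_1T_2-T_2T_1$. Since $T_1^3=(a^2+b)T_1+ab$, we have
$$
\HH(X,G)=H/(a^2+b)J .
$$
Modulo $J$, the braid relation gives $T_1=T_2$, so $H/J=R[T]/(T^2-aT-b)$. Hence $H=R\oplus RT_1\oplus J$, and $J$ is free with basis
$$
T_2-T_1,\quad T_1T_2-T_1^2,\quad T_2T_1-T_1^2,\quad T_1T_2T_1-T_1^3 .
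$$
This proves the formula for $\HH(X,G)$. For the parameters \eqref{qpar} we have $a^2+b=q_1^2-q_1q_2+q_2^2$, which is neither zero nor a unit. So $\HH(X,G)$ has nonzero torsion.
\end{proof}

\begin{remark}
The dimension of the specialized algebra jumps from $2$ to $6$ on the curve $q_1^2-q_1q_2+q_2^2=0$. This curve misses the point $q_1=q_2=1$, in agreement with formal flatness.

Since both $X$ and $X^G$ are contractible, $X$ is equivariantly homotopy equivalent to $\CC^3$ with a linear reflection. So even the equivariant homotopy type of $X$ does not decide the algebraic PBW theorem. We do not know whether there is a counterexample with $X$ projective and $\pi_2(X)\otimes\QQ=0$.
\end{remark}

\section{A review of related results}

\subsection{Earlier freeness theorems}

For affine and double affine Hecke algebras, see \cite{Ch}. The algebraic PBW theorem for Riemann surfaces is due to Etingof, Oblomkov and Rains \cite{EOR} and to Etingof and Rains \cite{ER}. Generic Hecke algebras of infinite complex reflection groups are studied in \cite{DM}.

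The Brou\'e--Malle--Rouquier conjecture was already a theorem, by the work of many authors; in that case our contribution is the proof and the bases. Losev \cite{Lo} proved a weak form of the conjecture using Cherednik algebras. The case of characteristic zero is assembled in \cite{Et2}, and the last groups over $\ZZ$ were treated by Tsuchioka \cite{Ts}. Recently Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP} gave a single computer procedure which verifies it for each exceptional group.

The parabolic freeness conjecture was known for real reflection groups, for a number of groups of rank $2$, and for particular parabolic subgroups of other groups. See \cite{CC}, and the list in \cite{CCPP}, Subsection 2.3.

\subsection{Sources of the method}

The remark that a spanning set of the right size is a basis, thanks to formal flatness, goes back to \cite{BMR}. A sheaf-theoretic proof of flatness, in the setting of Coxeter groups, appears in \cite{ER}.

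The closest antecedent of the geodesic basis is the work of Honda, Krutowski, Tian and Yuan \cite{HKTY}. For compact $X$ with $\pi_2(X)\otimes\QQ=0$, they identify the formal Hecke algebra (with $a_{0Y}=1$) with the degree zero part of a deformed wrapped Floer cohomology of a cotangent fiber. Generators of such Floer complexes correspond to geodesics, and they point to Morse theory on the space of orbifold paths as a model. Their deformation parameters are formal.

Lemma \ref{short} is a variant of classical curve shortening. The passage from stabilizers to the whole orbifold parallels the theorem of Gromov and Haefliger that nonpositively curved orbifolds are developable; see \cite{BH}. In the counterexample, the surface $S$ is one of those of tom Dieck and Petrie \cite{DP}. The threefold is modeled on Zeeman's twist-spinning \cite{Ze}: its braid group is the group of the $3$-twist-spun trefoil.

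\end{document}
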